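\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{choice}[theorem]{Choice of constants}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\ff}{\mathbb F}
\newcommand{\uu}{\mathbb U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Kazhdan subgroups of almost hyperbolic manifold groups}
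\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, for every $\eps>0$ and in every sufficiently large dimension, closed Riemannian manifolds with sectional curvature in $[-1-\eps,-1]$ whose fundamental groups contain infinite quasiconvex subgroups with property (T). In particular, no pinching constant, and so not strict quarter-pinching, forces the fundamental group of a closed negatively curved manifold to be cubulable or to have the Haagerup property. The subgroups are obtained by filling the cusps of a Kleinian reflection group along Reed--Muller codes.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in negative curvature is to decide which properties of real hyperbolic manifolds survive when the curvature is allowed to vary. In dimension $3$ the fundamental group of a closed negatively curved manifold is always \emph{cubulable}: it acts properly and cocompactly on a CAT(0) cube complex. This follows from geometrization and \cite{KM12,BW12}. Cubulable groups have the \emph{Haagerup property} (they are \emph{a-T-menable}), meaning that they act metrically properly by isometries on a Hilbert space. So do the fundamental groups of real hyperbolic manifolds of any dimension \cite{CCJJV}.

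Quaternionic hyperbolic manifolds lie at the other extreme, since their fundamental groups have Kazhdan's property (T). Their sectional curvatures fill the interval $[-4,-1]$, and this cannot be improved. By superrigidity, these groups do not act properly on any \emph{strictly quarter-pinched} Hadamard manifold, that is, one with curvature in $(-4,-1]$; see \cite{Co92,He91,YZ91,MSY93}. This suggests the following questions, which we believe go back to Gromov's discussion of a-T-menability in \cite[\S7]{Gr93}.

\begin{question}\label{q:T}
Can an infinite group with property (T) act properly by isometries on a strictly quarter-pinched Hadamard manifold?
\end{question}

\begin{question}\label{q:H}
Does the fundamental group of a closed strictly quarter-pinched manifold have the Haagerup property? Is there at least some $\eps>0$ for which curvature in $[-1-\eps,-1]$ implies it?
\end{question}

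The classical examples with curvature close to $-1$ support a positive answer to Question~\ref{q:H}. Those of Farrell--Jones \cite{FJ89} are homeomorphic to hyperbolic manifolds. Those of Gromov--Thurston \cite{GT87} and Ontaneda \cite{On20} were cubulated by Giralt \cite{Gi17} and Lafont--Ruffoni \cite{LR24}. We show that the answer to Question~\ref{q:T} is yes, and that the answer to both parts of Question~\ref{q:H} is no.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $n(\eps)$ such that, in every dimension at least $n(\eps)$, there exist:
\begin{enumerate}
\item\label{item:open} a complete, convex cocompact Riemannian manifold $M$ with sectional curvature in $[-1-\eps,-1]$ such that $\pi_1(M)$ is infinite and has property (T);
\item\label{item:closed} a closed Riemannian manifold $\widehat M$ with sectional curvature in $[-1-\eps,-1]$ such that $\pi_1(\widehat M)$ contains $\pi_1(M)$ as a quasiconvex subgroup.
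\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
The group $\pi_1(\widehat M)$ does not have the Haagerup property. It has no metrically proper action on a CAT(0) cube complex, or on a real or complex hyperbolic space. In particular it is not cubulable.
\end{corollary}

\begin{remark}[Earlier constructions]
Our starting point is the work of Manning--Ruffoni \cite{MR26}. They found Kazhdan subgroups in negatively curved $3$-pseudomanifold groups by coning off the boundary of a Kleinian manifold. Their subgroups come from \cite{LMW19}, and have property (T) by the spectral criterion on links. That criterion also gives a fixed point in every Hadamard manifold \cite{Wa00,IN05}, so it cannot produce Riemannian examples. The negatively curved examples of \cite[Remarks 5.5, 5.6]{LR25} start from a closed manifold with Kazhdan fundamental group, and the superrigidity above prevents the locally symmetric choices from being strictly quarter-pinched. Theorem~\ref{thm:main} therefore requires a different source of property (T).
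\end{remark}

\begin{remark}[The dimension]
The number $n(\eps)$ that we obtain is very large, and tends to infinity as $\eps\to0$. We prove nothing about a fixed dimension as $\eps\to0$. We also do not claim that $\pi_1(\widehat M)$ itself has property (T).
\end{remark}

\begin{remark}[Borrowed ideas]
Quotients of cubes and Euclidean spaces by codes and lattices were used as obstructions to Hilbert embeddings by Khot--Naor \cite{KN06}. That local testability of a code yields many slowly varying functions on the quotient cube is the idea behind the short code of \cite{BGHMRS}. Slow deformation of the cross-sections of a warped metric goes back to \cite{GT87,FJ89}. Beyond standard facts, part~\eqref{item:open} uses only the testing theorem of \cite{BKSSZ,HSS13}. Part~\eqref{item:closed} also uses Ontaneda's Riemannian hyperbolization.
\end{remark}

\subsection*{Outline of the paper}
We begin with a right-angled group generated by inversions in unit spheres centered at points of a high-dimensional lattice. We kill a sublattice, and we kill a binary code inside each large finite subgroup. In a unitary representation of the quotient, the binary codes force two averaging operators to agree. The sublattice forces them to disagree on every nonconstant, slowly varying function. This gives property (T). Geometrically, the disagreement amounts only to a bounded linear distortion of a cusp cross-section, and such a distortion can be undone with an arbitrarily small change of curvature.

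In \S\ref{sec:prelim} we collect facts about curvature and codes. In \S\ref{sec:group} we construct the reflection group and prove property (T) for its quotient. In \S\ref{sec:fill} we show how to fill cusps with curvature estimates that do not depend on the dimension. The main results are proved in \S\ref{sec:proofs}, and \S\ref{sec:questions} lists some questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Almost hyperbolic metrics}
We call a Riemannian metric \emph{$\eps$-hyperbolic} if its sectional curvatures lie in $[-1-\eps,-1+\eps]$. We always assume $\eps<1$. Write $\uu=\rr^n\times[0,\infty)$, with points $z=(a,h)$. The hyperbolic metric on the interior of $\uu$ is $(|da|^2+dh^2)/h^2$. A similarity of $\rr^n$ of ratio $\kappa$ extends to $\uu$ by $h\mapsto\kappa h$.

The norm of a multilinear map always means its supremum on unit vectors.

\begin{lemma}\label{lem:curv}
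Given $\eps>0$ and $K\ge1$ there is $\eta>0$, independent of $n$, with the following property. Suppose a metric $\bar g$ on an open subset of $\uu$ satisfies $K^{-1}|\cdot|^2\le\bar g\le K|\cdot|^2$ and
\[
\bigl||dh|_{\bar g}-1\bigr|\le\eta,\qquad h\|D\bar g\|\le\eta,\qquad h^2\|D^2\bar g\|\le\eta .
\]
Then $\bar g/h^2$ is $\eps$-hyperbolic.
\end{lemma}

\begin{proof}
For $\bar g$-orthonormal vectors $X,Y$, the sectional curvature of $\bar g/h^2$ is
\[
h^2\sec_{\bar g}(X,Y)+h\bigl(\operatorname{Hess}_{\bar g}h(X,X)+\operatorname{Hess}_{\bar g}h(Y,Y)\bigr)-|dh|_{\bar g}^2 .
\]
The Christoffel symbol $\Xi$ of $\bar g$, viewed as a vector-valued bilinear map, has norm at most $\frac32K\|D\bar g\|$. We have $\operatorname{Hess}_{\bar g}h=-dh\circ\Xi$. The curvature tensor of $\bar g$ is a combination of four values of $D^2\bar g$ and two values of $\bar g(\Xi,\Xi)$. No traces occur, so the expression above is $-1+O_K(\eta)$ uniformly in $n$.
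\end{proof}

A metric $g$ on the interior of a manifold with boundary is \emph{asymptotically hyperbolic} if near each boundary point $g=\bar g/x^2$, where $x$ is a defining function for the boundary, $\bar g$ is a metric smooth up to the boundary, and $|dx|_{\bar g}=1$ on the boundary. If the manifold is compact, then $g$ is complete.

\begin{lemma}\label{lem:end}
Suppose the interior of a compact manifold $\overline M$ carries an asymptotically hyperbolic, $\eps$-hyperbolic metric. After a change near the boundary, the metric is still $\eps$-hyperbolic and its end is $[t_0,\infty)\times\partial\overline M$ with metric $dt^2+e^{2t}g_\partial$, for some metric $g_\partial$. In particular it is convex cocompact.
\end{lemma}

\begin{proof}
Fix a smooth function $u\colon\rr\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. In a suitable collar the metric is $(dx^2+g_x)/x^2$, where $g_x$ is a smooth family of metrics on $\partial\overline M$ \cite[\S5]{GL91}. Replace $g_x$ by $g_{x\,u(x/x_0-1)}$. In boundary charts, the three quantities in Lemma~\ref{lem:curv} are $O(x_0)$ on $\{x\le2x_0\}$. Take $x_0$ small and put $t=-\log x$. The compact sets $\{t\le\text{const}\}$ have convex boundary.
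\end{proof}

We keep the notation $u$ for this step function.

\subsection{Closing off an end}
We use the following form of Ontaneda's Riemannian hyperbolization.

\begin{theorem}[{\cite[\S11]{On20}}]\label{thm:ont}
Let $Z$ be a closed connected manifold which bounds a compact smooth manifold, and suppose that $\operatorname{Wh}(\pi_1Z)=0$. Let $g_Z$ be a metric on $Z$ and let $\eps>0$. Then there are arbitrarily large $t_1$ for which some compact $\eps$-hyperbolic manifold has boundary $Z$ and a boundary collar isometric to $[t_1,t_1+1)\times Z$ with the metric $dt^2+e^{2t}g_Z$.
\end{theorem}

This is the hyperbolization of a manifold with one cone point of link $Z$, with a large ball about the cone point removed. It is the piece to which a cusp is attached in the proof of Ontaneda's Theorem A and its Addendum. That the construction uses only the stated hypotheses on $Z$ is recorded in \cite[\S1]{Be13}.

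\subsection{Reed--Muller codes}\label{sec:codes}
Let $p$ be a prime, let $\nu>r\ge1$, and let $\Omega=\ff_p^\nu$. Denote by $\cD_p\subset\ff_p^\Omega$ the space of polynomial functions of degree at most $r(p-1)$. Its orthogonal complement $\cC_p=\cD_p^\perp$ consists of the polynomial functions of degree less than $(\nu-r)(p-1)$. A nonzero element of $\cD_p$ is nonzero on at least a fraction $p^{-r}$ of $\Omega$. A nonzero element of $\cC_2$ has at least $2^{r+1}$ nonzero coordinates. See \cite{AK98} for these facts.

Let $S\subset\Omega$ be the zero set of a uniformly random affine map $\Omega\to\ff_p^r$. Its indicator function lies in $\cD_p$. The events $\{i\in S\}$, for $i\in\Omega$, have probability $p^{-r}$ and are pairwise independent. If $p=2$, any three of them are independent. For $x\in\ff_p^\Omega$ put $x(S)=\sum_{i\in S}x_i$.

\begin{theorem}[\cite{BKSSZ} for $p=2$, \cite{HSS13} in general]\label{thm:test}
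There is $c_p>0$, depending only on $p$, such that every $x\in\ff_p^\Omega$ satisfies
\[
\mathbb P\bigl(x(S)\ne0\bigr)\ge c_p\min\{p^{-r}\dist(x,\cC_p),\,1\},
\]
where $\dist$ is the unnormalized Hamming distance.
\end{theorem}

The references bound the probability that $x$ has degree $(\nu-r)(p-1)$ on a random affine subspace of codimension $r$. This happens exactly when the sum of $x$ over the subspace is nonzero. Our affine map is onto with probability at least $1/4$, and then $S$ is a uniformly random such subspace.

\section{The reflection group and its quotient with property (T)}\label{sec:group}

\begin{choice}\label{choice}
In this section $p\ge5$ is a prime and $r\ge8$ is an integer. Put $\zeta=e^{2\pi\sqrt{-1}/p}$ and
\[
\gamma=\min\{2^{-r-1},\ p^{-r}(1-\cos(2\pi/p))\},\qquad\eta=\gamma^2/10 .
\]
\end{choice}

\subsection{The lattice}
Let $m$ be a large integer. Put $I=\ff_p^m$, $k=|I|$ and $\Omega=I\times\ff_p^{3m}$, with projection $\pr\colon\Omega\to I$. Choose a subset $J\subset I$ whose cardinality is a power of $2$ greater than $k/2$, and identify $J$ with a vector space over $\ff_2$ in any way. From \S\ref{sec:codes} we obtain codes $\cC_p,\cD_p\subset\ff_p^\Omega$ and $\cC_2,\cD_2\subset\ff_2^J$.

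We regard $\psi\in\cD_2$ as a function $I\to\{0,1\}\subset\rr$ which vanishes outside $J$. For $\phi\in\cD_p$ put $\beta(\phi)=\avg_{i\in\Omega}\zeta^{\phi(i)}$. Then
\begin{equation}\label{eq:gaps}
\avg_{j\in I}\psi(j)\ge\gamma\ \text{ if }\psi\ne0,\qquad|\beta(\phi)|^2\le1-\gamma\ \text{ if $\phi$ is nonconstant.}
\end{equation}
For the second inequality, note that $|\beta(\phi)|^2$ is the average of $\operatorname{Re}\zeta^{\phi(i)-\phi(i')}$, and that $\phi(i)\neq\phi(i')$ for at least a fraction $p^{-r}$ of the pairs.

Let $L=\zz^\Omega$, with standard basis $(e_i)$, and let $\Lambda<L$ be the preimage of $\cC_p$. The characters of $L/\Lambda$ are the functions $\chi_\phi(x)=\zeta^{\langle\phi,x\rangle}$ with $\phi\in\cD_p$. Define homomorphisms
\[
\deg\colon L\to\ff_p,\quad\deg(e_i)=1,\qquad\qquad\lambda\colon L\to I,\quad\lambda(e_i)=\pr(i).
\]
Both vanish on $\Lambda$, because $\cD_p$ contains the affine functions. We call $\lambda(x)$ the \emph{label} of $x$.

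\begin{lemma}\label{lem:sample}
If $m$ is large, there are signs $\tau_j=\pm1$ and vectors $\sigma_j\in L$, for $j\in I$, with the following properties.
\begin{enumerate}
\item\label{s1} The $\sigma_j$ have disjoint supports, and each is of the form $e_i$, or $e_i+e_{i'}-e_{i''}$ with $i,i',i''$ distinct. Moreover $\lambda(\sigma_j)=j$.
\item\label{s2} For every $\phi\in\cD_p$, writing $\beta=\beta(\phi)$, the numbers
\[
\mu^+(\phi)=\avg_j\chi_\phi(\sigma_j),\qquad\mu^-(\phi)=\avg_j\tau_j\chi_\phi(\sigma_j)
\]
satisfy $\bigl|\mu^\pm(\phi)-\tfrac12\beta(1\pm|\beta|^2)\bigr|\le\eta$.
\item\label{s3} For every $\psi\in\cD_2$ and $j_0\in I$ we have $\bigl|\avg_j\tau_j\psi(j_0+j)\bigr|\le\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Make the following choices independently for each $j$. Choose $\tau_j$ uniformly. If $\tau_j=1$, put $\sigma_j=e_i$ with $i$ uniform in $\pr^{-1}(j)$. If $\tau_j=-1$, put $\sigma_j=e_i+e_{i'}-e_{i''}$ with $(i,i',i'')$ uniform subject to $\pr(i+i'-i'')=j$.

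At most $3k$ points of $\Omega$ are chosen, and any two coincide with probability at most $k^{-3}$. So \eqref{s1} fails with probability $O(1/k)$.

Each quantity in \eqref{s2} and \eqref{s3} is an average of $k$ independent variables of modulus at most $1$. When $j$ is uniform, the point $i$ or the triple $(i,i',i'')$ is uniform. Hence the expectations are $\frac12\beta(1\pm|\beta|^2)$ and $0$ respectively. By Hoeffding's inequality each condition fails with probability at most $4e^{-\eta^2k/4}$. The logarithm of the number of conditions is bounded by a polynomial in $m$, whereas $k=p^m$.
\end{proof}

Fix such $m$, $\tau_j$ and $\sigma_j$, and note that $\deg\sigma_j=1$. Complete the $\sigma_j$ to a basis of $L$ using standard basis vectors, omitting the first one in the expression for each $\sigma_j$. Let $g_0$ be the inner product on $\rr^\Omega$ for which this basis is orthogonal, the $\sigma_j$ have length $1$, and the other basis vectors have length $3$. On a block of three coordinates it is $a_1^2+9(a_2-a_1)^2+9(a_3+a_1)^2$, so
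\begin{equation}\label{eq:K}
\tfrac1{100}|\cdot|^2\le g_0\le100\,|\cdot|^2 .
\end{equation}

\subsection{The group}\label{sec:H}
Let $s\ge1$ and $n'\ge0$ be integers, to be chosen in \S\ref{sec:proofs}, and put
\[
\rr^n=\rr^\Omega\oplus(\rr^{s-1})^J\oplus\rr^{n'} .
\]
Extend $g_0$ by the standard inner product on the last two summands. For the rest of \S\ref{sec:group}, Euclidean distances in $\uu$ are measured with $g_0+dh^2$, and the hyperbolic metric is $(g_0+dh^2)/h^2$.

Let $\cX=\{x\in L:\deg x=0,\ \lambda(x)\in J\}$. A \emph{mirror} is a unit hemisphere in $\uu$ centered at a point of $\cX$. Suppose that $x\ne x'$ in $\cX$ are at distance at most $2$. Then $x-x'=\sum c_j\sigma_j$ with $\sum c_j^2\le4$ and $\sum c_j\equiv0\pmod p$. Since $p\ge5$, this forces $\sum c_j=0$. There are two possibilities:
\begin{itemize}
\item $x-x'=\sigma_{j_1}-\sigma_{j_2}$, and the mirrors are orthogonal;
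\item $x-x'=\sigma_{j_1}+\sigma_{j_2}-\sigma_{j_3}-\sigma_{j_4}$ with distinct indices, and the mirrors are tangent.
\end{itemize}
Tangent pairs exist: add to any point of $\cX$ a vector of the second kind with $j_1+j_2=j_3+j_4$.

Thus the inversions $\iota_x$ in the mirrors generate a discrete right-angled reflection group $W$. The closed common exterior $P\subset\uu$ of the mirrors is a strict fundamental domain. The stabilizer $W_z$ of a point $z\in P$ is generated by the inversions in the mirrors through $z$.

The translation group $\Lambda$ preserves $\cX$ and the labels. Define
\[
H=W\rtimes\Lambda,\qquad\ell\colon H\to\ff_2^J,\qquad\Gamma=\ell^{-1}(\cC_2),
\]
where $\ell$ kills $\Lambda$ and sends $\iota_x$ to the basis vector indexed by $\lambda(x)$. The subgroup $\Gamma$ is normal and has finite index.

The \emph{special points} are $\infty$, the points of tangency of two mirrors, and the \emph{clique points}, which are the $y\in L$ with $\deg y=\pm1$. The finite special points lie in $P$, and they form finitely many $\Lambda$-orbits. Put $N_\infty=\Lambda$, and $N_q=\Gamma\cap W_q$ for a finite special point $q$.

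If $\deg y=\mp1$, the mirrors through $y$ are centered at the points $y\pm\sigma_j$ with $\lambda(y)\pm j\in J$. They are pairwise orthogonal, and there is exactly one with each label in $J$. So $\ell$ identifies $W_y$ with $\ff_2^J$ and $N_y$ with $\cC_2$.

\subsection{Property (T)}

\begin{proposition}\label{prop:T}
Let $G$ be the quotient of $H$ by the normal closure of $\Lambda$ and of the groups $N_y$, for all clique points $y$. Then $G$ has property (T).
\end{proposition}

\begin{proof}
For $c\in\ff_p$ let $Q_c$ be the set of elements of degree $c$ in the finite group $L/\Lambda$. The group $G$ is generated by the images of the $\iota_x$, and these depend only on the class of $x$ in $Q_0$. Put $\iota_x=1$ if $x\in Q_0$ has label outside $J$. Fix a unitary representation of $G$ and a vector $\xi$, and define
\[
\Delta=\avg_{x\in Q_0}(1-\iota_x),\qquad v(x)=(1-\iota_x)\xi .
\]
We will show that $\|\Delta\xi\|^2\ge\frac\gamma2\langle\Delta\xi,\xi\rangle$. Then $\Delta$ has no spectrum in $(0,\gamma/2)$ in any unitary representation, which gives property (T).

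For $y\in Q_{-1}$ put
\[
v^+(y)=\avg_jv(y+\sigma_j),\qquad v^-(y)=\avg_j\tau_j\,v(y+\sigma_j).
\]
Norms of these functions are $L^2$ norms for the uniform probability measures. Since $\iota_x^2=1$, we have $\|v\|^2=2\langle\Delta\xi,\xi\rangle$.

\emph{Step 1: the binary code.} Fix $y\in Q_{-1}$. The elements $\iota_{y+\sigma_j}$ generate a quotient of $\ff_2^J/\cC_2$, a group whose dual is $\cD_2$. Decompose $\xi=\sum_{\psi\in\cD_2}\xi_\psi$ into orthogonal eigenvectors. Then
\[
v(y+\sigma_j)=2\sum_{\psi\ne0}\psi(\lambda(y)+j)\,\xi_\psi .
\]
Write $\bar\psi=\avg_j\psi(j)$. With all sums taken over $\psi\ne0$, we get
\[
\avg_j\|v(y+\sigma_j)\|^2=4\sum\bar\psi\,\|\xi_\psi\|^2,\qquad\|v^+(y)\|^2=4\sum\bar\psi^2\|\xi_\psi\|^2 ,
\]
and $\|v^-(y)\|^2\le4\eta^2\sum\|\xi_\psi\|^2$ by Lemma~\ref{lem:sample}\eqref{s3}. By \eqref{eq:gaps} we have $\bar\psi\ge\gamma$. Averaging over $y$ gives
\begin{equation}\label{eq:clique}
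\|v^+\|^2\ge\gamma\|v\|^2,\qquad\|v^-\|\le\frac\eta\gamma\|v^+\| .
\end{equation}

\emph{Step 2: the lattice.} The dual of $Q_0$ is $\cD_p$ modulo constants. Choose representatives $\phi$, including $0$, and expand $v=\sum_\phi\chi_\phi\,\hat v_\phi$. Then $\hat v_0=\Delta\xi$. The $\chi_\phi$ are also orthonormal on $Q_{-1}$, and there
\[
v^\pm=\sum_\phi\mu^\pm(\phi)\,\chi_\phi\,\hat v_\phi .
\]
For $\phi\ne0$, Lemma~\ref{lem:sample}\eqref{s2} and \eqref{eq:gaps} give $|\mu^+|\le|\beta|+\eta$ and $|\mu^-|\ge\frac\gamma2|\beta|-\eta$. Hence $|\mu^+|\le(2|\mu^-|+3\eta)/\gamma$. By Parseval's identity and \eqref{eq:clique},
\[
\|v^+\|\le\|\Delta\xi\|+\frac{2\|v^-\|+3\eta\|v\|}{\gamma}\le\|\Delta\xi\|+\frac{5\eta}{\gamma^2}\|v^+\|=\|\Delta\xi\|+\tfrac12\|v^+\| .
\]
Therefore $\|\Delta\xi\|^2\ge\frac14\|v^+\|^2\ge\frac\gamma4\|v\|^2=\frac\gamma2\langle\Delta\xi,\xi\rangle$.
\end{proof}

\subsection{The cusp regions}\label{sec:cusps}
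For $c\in\ff_2^J$, let $A(c)$ be the linear isometry which is $(-1)^{c_j}$ on the $j$-th copy of $\rr^{s-1}$ and is the identity on the other summands of $\rr^n$. It commutes with $H$, preserves $P$, and fixes the special points. The \emph{twisted action} of $H$ is $w\cdot z=A(\ell(w))\,w(z)$. From now on $\Gamma$ and the $N_q$ act in this way. The twist will be used in Proposition~\ref{prop:dev}.

Let $X$ be the union of the $W$-translates of $P\smallsetminus\{\text{special points}\}$. A point of $P$ which is not a point of tangency has finite stabilizer in $W$, and the translates of $P$ by that stabilizer cover a neighborhood of it. So $X$ is a manifold with boundary whose interior is hyperbolic space, and $H$ acts properly on it.

The \emph{cusp regions} are the $H$-translates of the sets
\[
O_\infty=\{z\in\uu:\dist(z,L)\ge10\},\qquad O_q=W_q\bigl(P\cap\Ball(q,\tfrac1{10})\bigr)\smallsetminus\{q\},
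\]
where $q$ is a finite special point and balls are closed. These sets are invariant under every $A(c)$. By \emph{$q$-coordinates} we mean those obtained by translating $q$ to $0$ and inverting in the unit sphere.

\begin{lemma}\label{lem:cusps}\leavevmode
\begin{enumerate}
\item\label{c1} Distinct cusp regions are disjoint, and the stabilizer of $O_q$ in $\Gamma$ is $N_q$. The complement of the cusp regions in $X$ is relatively compact modulo $\Gamma$.
\item\label{c2} In $q$-coordinates, $W_q$ is a Euclidean reflection group and $O_q=\{z:\dist(z,W_q0)\ge10\}$. If $q$ is a clique point, then $W_q$ is generated by the reflections $a_j\mapsto1-a_j$, $j\in J$, in suitable orthonormal coordinates.
\item\label{c3} If $q$ is a point of tangency, then in $q$-coordinates $N_q$ is a group of translations of rank $1$, $2$ or $3$.
\item\label{c4} $\Gamma$ acts freely on the complement of the cusp regions in $X$.
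\end{enumerate}
\end{lemma}

\begin{proof}
A point of tangency $q$ has exactly four non-integral coordinates in our orthogonal basis of $L$. They are half-integers, in the directions $\sigma_{j_1},\dots,\sigma_{j_4}$. It follows that, for every finite special point $q$, the distance from $q$ to a point of $L\smallsetminus\{q\}$ is either $1$ or at least $\sqrt2$. So $\Ball(q,\frac1{10})$ meets only the mirrors through $q$. The finite special points lie in $\frac12L$, within distance $1$ of $L$. Hence these balls are disjoint from one another and from $O_\infty\subset P$. Since $P$ is a strict fundamental domain for $W$, this proves \eqref{c1}.

In $q$-coordinates, a mirror through $q$ with center $x$ becomes the bisector of $0$ and the unit vector $x-q$. These bisectors bound the Dirichlet domain of $0$ for $W_q$, and the punctured ball becomes $\{|z|\ge10\}$. This proves \eqref{c2}.

The centers of the mirrors through a point of tangency $q$ are among the six points $q+\frac12(\pm\sigma_{j_1}\pm\sigma_{j_2}\pm\sigma_{j_3}\pm\sigma_{j_4})$ with two signs of each kind. These form three antipodal pairs in mutually orthogonal directions. So $W_q$ is a product of three factors, each generated by at most two parallel reflections, and some factor is infinite. Orthogonal mirrors have different labels, so different factors have disjoint sets of labels. If $w\in N_q$, then $\ell(w)\in\cC_2$ has at most six nonzero coordinates, and hence is zero. So the twist is trivial and each component of $w$ has even length. This proves \eqref{c3}.

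For \eqref{c4}, suppose that $1\ne w\in\Gamma$ fixes $z\in X$. After conjugating in $H$ we may assume $z\in P$. Write $w=w_0w_1$ with $w_0\in W$ and $w_1\in\Lambda$. The point $A(\ell(w))w_1z$ lies in $P$ and is sent to $z$ by $w_0$, so it equals $z$. Comparing $\rr^\Omega$-components gives $w_1=1$. Hence $w$ is a product of inversions in pairwise orthogonal mirrors through $z$.

Let $x$ be one of their centers. The others have the form $x+\sigma_j-\sigma_{j'}$, and any two of these share $j$ or share $j'$. It follows that they all share $j$ or all share $j'$. Thus the centers have the form $y\pm\sigma_j$ for a single clique point $y$, and $w\in N_y\cong\cC_2$. In particular there are at least $2^{r+1}$ of them. Each gives an equation $\pm2\langle z-y,\sigma_j\rangle=|z-y|^2$. Summing the squares, we get $2^{r+1}|z-y|^4\le4|z-y|^2$. Since $r\ge8$, this gives $|z-y|<\frac1{10}$, so $z\in O_y$.
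\end{proof}

\section{Finding fillings with controlled curvature}\label{sec:fill}

In this section distances in $\uu$ are the standard ones. Our fillings are performed on manifolds with boundary, and they change the boundary at infinity as well as the interior.

\subsection{Developments and fillings}
A \emph{model} $(B,N)$ in $\rr^n=\rr^d\times\rr^{n-d}$ consists of a set $B=B_1^d\times\{0\}$ and a discrete group $N$ of Euclidean isometries, of one of two kinds.
\begin{itemize}
\item $B_1=\zz$, and $N$ is a finite index subgroup of the translation group $\zz^d$.
\item $B_1=\{0,1\}$, and $N$ is a finite group which acts on $\rr^d$ by products of the reflections $a_i\mapsto1-a_i$, and on $\rr^{n-d}$ linearly.
\end{itemize}

For each kind fix a smooth function $f_1\colon\rr\to[0,\infty)$, invariant under the symmetries of $B_1$, obtained by rounding off the corners of $\dist(\cdot,B_1)^2$. We require that $f_1$ be monotone between each point of $B_1$ and the adjacent corners, and that $\frac14\dist(\cdot,B_1)^2\le f_1\le\dist(\cdot,B_1)^2$. Define $N$-invariant functions
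\[
f(a)=\sum_{i\le d}f_1(a_i)+\sum_{i>d}a_i^2,\qquad\rho(a,h)=\sqrt{h^2+f(a)} .
\]
We have $(f_1')^2=O(f_1)$, and $D^2f$ is diagonal with bounded entries. So there is an absolute constant $C$ such that, where $\rho>0$,
\begin{equation}\label{eq:rho}
\tfrac12\dist(\cdot,B)\le\rho\le\dist(\cdot,B),\qquad\|D\rho\|\le C,\qquad\|D^2\rho\|\le C/\rho .
\end{equation}

Let $R_0\ge1$. The set $\{\rho>R_0\}$ is contractible, as one sees by pushing upwards. The \emph{shell} $\Sigma=\{R_0<\rho<2R_0\}$ is connected. Indeed, it projects with interval fibers onto $\{f<4R_0^2\}$. That set contains the unit edges between points of $B$, and each of its points can be joined to $B$ without increasing $f$.

\begin{definition}\label{def:dev}
A \emph{$\delta$-development} of a model $(B,N)$ consists of a homomorphism $\theta$ from $N$ to the similarities of $\rr^n$, and similarities $\Phi_b$ for $b\in B$, such that:
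\begin{itemize}
\item[(D1)] $\Phi_{wb}\circ w=\theta(w)\circ\Phi_b$ for all $w\in N$ and $b\in B$.
\item[(D2)] If $|b-b'|=1$, then $\Phi_b^{-1}\Phi_{b'}$ moves $b'$ by at most $\delta$, and its linear part is within $\delta$ of the identity.
\item[(D3)] If $1\le R\le1/\delta$ and $\Phi_b(\Ball(b,R))$ meets $\Phi_{b'}(\Ball(b',R))$, then $|b-wb'|\le10R$ for some $w\in\ker\theta$.
\item[(D4)] Either $\theta$ is trivial, or $\theta(N)$ is generated by a similarity of ratio different from $1$ whose fixed point lies in no $\Phi_b(\Ball(b,1/\delta))$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:fill}
Given $\eps>0$ and $K,R_0\ge1$ there is $\delta=\delta(\eps,K,R_0)>0$, independent of $n$ and $d$, with the following property. Let $(B,N)$ be a model with a $\delta$-development. Let $g_0$ be an $N$-invariant inner product with $K^{-1}|\cdot|^2\le g_0\le K|\cdot|^2$. Then $N$ acts freely on $\{\rho\le2R_0\}$, and there is a connected manifold with boundary $Y$ such that:
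\begin{enumerate}
\item $Y$ contains $\Sigma/N$ as an open subset, and the complement in $Y$ of $\{R_0<\rho<R'\}/N$ is compact whenever $R_0<R'\le2R_0$.
\item The interior of $Y$ has an asymptotically hyperbolic, $\eps$-hyperbolic metric which equals $(g_0+dh^2)/h^2$ on $\Sigma/N$.
\item $\pi_1(Y)=\theta(N)$, and the inclusion of $\Sigma/N$ induces the composition $\pi_1(\Sigma/N)\to N\to\theta(N)$.
\item If $\theta$ is nontrivial, then $Y$ contains a closed geodesic.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: removing the linear distortion.} For $T\ge1$ consider
\[
\bar g=dh^2+(1-\tilde u)g_0+\tilde u\,|da|^2,\qquad\tilde u=u\Bigl(\frac1T\log\frac{\rho}{2R_0}\Bigr).
\]
Since $h\le\rho$, the bounds \eqref{eq:rho} show that $h\|D\bar g\|$ and $h^2\|D^2\bar g\|$ are $O(K/T)$. By Lemma~\ref{lem:curv} we can fix $T=T(\eps,K)$ so that $\bar g/h^2$ is $\eps$-hyperbolic. This metric is $N$-invariant. It equals $(g_0+dh^2)/h^2$ where $\rho\le2R_0$. It is the standard hyperbolic metric where $\rho\ge R_1:=2R_0e^T$.

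Put $U=\{\rho\le3R_1\}$ and $R=6R_1$, so that $U$ lies within distance $R$ of $B$. In the rest of the proof, implicit constants depend only on $R$.

\emph{Step 2: patching the maps $\Phi_b$.} Fix a smooth partition of unity $(\omega_c)_{c\in B_1}$ on $\rr$, equivariant under the symmetries of $B_1$. We require that $\omega_c=1$ within distance $\frac13$ of $c$, and that only $\omega_c$ and $\omega_{c+1}$ be nonzero between consecutive points $c,c+1$ of $B_1$. Define
\[
\Phi\colon\uu\to\uu,\qquad\Phi(a,h)=\sum_{b\in B}\Bigl(\prod_{i\le d}\omega_{b_i}(a_i)\Bigr)\Phi_b(a,h).
\]
By (D1) this map is $\theta$-equivariant. We claim that, for each $b\in B$,
\begin{equation}\label{eq:C3}
\|\Phi_b^{-1}\Phi-\operatorname{id}\|_{C^3}=O(\delta)\quad\text{on }\Ball(b,30R).
\end{equation}
At a point of this ball, at most $9(30R)^2$ indices $i\le d$ have $|a_i-b_i|\ge\frac13$. Near that point, the factors belonging to all other indices are constant, equal to $0$ or $1$. So only $O(1)$ points $b'\in B$ contribute to the sum, and their weights have $C^3$ norm $O(1)$. Each such $b'$ is joined to $b$ by $O(1)$ unit edges. By (D2), the affine map $\Phi_b^{-1}\Phi_{b'}$ is within $O(\delta)$ of the identity on the ball. Since $\Phi_b^{-1}$ commutes with convex combinations, \eqref{eq:C3} follows.

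For small $\delta$, the map $\Phi$ is therefore an embedding on each of these balls. It sends boundary to boundary and interior to interior. It also maps $\Ball(b,R)$ into $\Phi_b(\Ball(b,2R))$.

\emph{Step 3: a global embedding.} Suppose that $z,z'\in U$ and $\Phi(z)=\Phi(z')$. Choose $b,b'\in B$ within distance $R$ of $z,z'$. By (D3) there is $w\in\ker\theta$ with $|b-wb'|\le20R$. The points $z$ and $wz'$ lie in $\Ball(b,30R)$ and have the same image, so $z=wz'$.

Let $Y_0$ be the closed ball $\uu\cup\{\infty\}$ if $\theta$ is trivial. Otherwise let $Y_0=(\uu\smallsetminus\{o\})/\theta(N)$, where $o$ is the fixed point. In both cases $Y_0$ is compact, its interior is hyperbolic, and $\pi_1(Y_0)=\theta(N)$. In the second case (D4) shows that $\Phi(U)$ misses the vertical ray from $o$, which projects to a closed geodesic. By the previous paragraph, $\Phi$ induces an embedding of the compact space $U/N$ in $Y_0$.

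Suppose that $w\in N$ fixes $z\in U$. Then $\theta(w)$ fixes $\Phi(z)$ and so is trivial. Hence $\Phi\circ w=\Phi$. As $\Phi$ is injective near $z$, we get $w=1$. So $N$ acts freely on $U$.

\emph{Step 4: the metric.} The last coordinate of $\Phi_b^{-1}\Phi$ is $\kappa(a)h$, where $\kappa$ is a weighted average of similarity ratios. As in Step 2, $\|\kappa-1\|_{C^3}=O(\delta)$. The pullback by $\Phi$ of the hyperbolic metric is $\bar g'/h^2$, where
\[
\bar g'=\kappa^{-2}(\Phi_b^{-1}\Phi)^*(|da|^2+dh^2).
\]
By \eqref{eq:C3}, $\bar g'$ is within $O(\delta)$ of the Euclidean metric in $C^2$ on $U$. Along $h=0$, the vector $\partial_h$ is a unit normal for $\bar g'$.

Give $U$ the metric
\[
\bigl((1-\hat u)\bar g+\hat u\,\bar g'\bigr)/h^2,\qquad\hat u=u(\rho/R_1-1).
\]
On the transition region $\bar g$ is Euclidean, $h\le2R_1$, and $\hat u$ has bounded $C^2$ norm by \eqref{eq:rho}. So Lemma~\ref{lem:curv} shows that this metric is $\eps$-hyperbolic once $\delta$ is small. It is $N$-invariant and asymptotically hyperbolic. Where $\rho\ge2R_1$ it agrees with the metric of $Y_0$, so it extends over the rest of $Y_0$.

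Let $Y$ be the complement in $Y_0$ of $\{\rho\le R_0\}/N$. Properties (1), (2) and (4) hold by construction. Pushing points of $U$ vertically upwards until $\rho\ge2R_0$ deformation retracts both $Y$ and $Y_0$ onto the same subspace. This gives (3), by the equivariance of $\Phi$.
\end{proof}

\subsection{Constructing developments}
We need developments for three models.
\begin{itemize}
\item The \emph{lattice model}: $B=\zz^\Omega$ with $\Omega=\ff_p^\nu$, and $N$ is the preimage of $\cC_p$.
\item The \emph{cube model}: $B=\{0,1\}^\Omega$ with $\Omega=\ff_2^\nu$, and $N=\cC_2$. Here $\rr^n$ contains $(\rr^s)^\Omega$, and $\rr^\Omega$ is spanned by the first axis of each copy of $\rr^s$. An element $c\in\cC_2\subset B$ acts by $a\mapsto c+L_ca$. The map $L_c$ is $(-1)^{c_i}$ on the $i$-th copy of $\rr^s$, and is the identity on the orthogonal complement of $(\rr^s)^\Omega$.
\item The \emph{torus model}: $B=N=\zz^d$ with $d\ge1$.
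\end{itemize}

\begin{proposition}\label{prop:dev}
Let $\delta>0$. There are a prime $p\ge5$ and an integer $r\ge8$ such that the following hold for every $\nu>r$.
\begin{enumerate}
\item For all large $n$, the lattice model has a $\delta$-development with $\theta$ trivial.
\item For some $s$ and all large $n$, the cube model has a $\delta$-development with $\theta$ trivial.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat the two models together, reading $p=2$ for the cube model. Put $\zeta=e^{2\pi\sqrt{-1}/p}$ and $\alpha=p^{-r}$. Let $V$ be the $L^2$ space of complex functions of the random set $S$ from \S\ref{sec:codes}, regarded as a real Euclidean space. Embed $V$ in $\rr^n$, orthogonally to $\rr^\Omega$ in the lattice model and to $(\rr^s)^\Omega$ in the cube model.

\emph{Step 1: positions and frames.} For $b\in B$ and $i\in\Omega$ define elements of $V$ by
\[
\chi_b=\zeta^{b(S)},\qquad F(b)=\frac{\chi_b}{(\zeta-1)\sqrt\alpha},\qquad v_i=\frac{\mathbf 1_{i\in S}-\alpha}{\sqrt{\alpha(1-\alpha)}} .
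\]
The first two depend only on the $N$-orbit of $b$. The $v_i$ are orthonormal, by pairwise independence. Define a linear isometric embedding $E_b\colon\rr^\Omega\to V$ by
\[
E_be_i=\chi_bv_i\ \ \text{(lattice model)},\qquad E_be_i=(-1)^{b_i}\chi_bv_i\ \ \text{(cube model)}.
\]

Suppose that $b$ and $b'=b+e_i$ lie in $B$. Then $F(b')-F(b)=\chi_b\mathbf 1_{i\in S}/\sqrt\alpha$, and so
\begin{equation}\label{eq:F}
|F(b')-F(b)-E_be_i|\le2\sqrt\alpha .
\end{equation}
In the lattice model, $\|E_{b'}-E_b\|\le|\zeta-1|\le2\pi/p$. In the cube model, for $a\perp e_i$ we have $(E_{b'}-E_b)a=-2\cdot\mathbf 1_{i\in S}\,E_ba$. This has norm $2\sqrt\alpha\,|a|$, since any three of our events are independent. Also $(E_{b'}-E_b)e_i=-2\cdot\mathbf 1_{i\notin S}\,\chi_bv_i$ has norm $2\sqrt\alpha$. Hence $\|E_{b'}-E_b\|\le4\sqrt\alpha$.

\emph{Step 2: completing the frames.} We first define orthogonal maps $U_b$ of $\rr^n$. In the lattice model put $U_b=1$.

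For the cube model let $\rr^s$ be the exterior algebra of $V$. For $\xi\in V$ let $\operatorname{cl}(\xi)$ be the sum of exterior multiplication and contraction by $\xi$. This is linear in $\xi$, and it is $|\xi|$ times an orthogonal map. Let $U_b$ act on the $i$-th copy of $\rr^s$ by $\operatorname{cl}(E_be_i)$, and as the identity on the complement of $(\rr^s)^\Omega$. Then $\|U_{b'}-U_b\|\le\|E_{b'}-E_b\|$. For $c\in\cC_2$ we have
\begin{equation}\label{eq:equiv}
E_{c\cdot b}=E_bL_c,\qquad U_{c\cdot b}=U_bL_c .
\end{equation}

In both models $E_b'=U_b|_{\rr^\Omega}$ and $E_b$ are isometric embeddings with orthogonal images. So
\[
\Theta_b=1-(E'_b-E_b)(E'_b-E_b)^*
\]
is an orthogonal involution with $\Theta_bE_b'=E_b$. It depends only on the $N$-orbit of $b$; for the cube model this follows from \eqref{eq:equiv}. Define isometries
\[
\Phi_b(a)=F(b)+\Theta_bU_b(a-b).
\]
Then (D1) and (D4) hold with $\theta$ trivial. The linear part of $\Phi_b$ restricts to $E_b$ on $\rr^\Omega$. So, by Step 1, the errors in (D2) are $O(1/p+\sqrt\alpha)$ in the lattice model and $O(\sqrt\alpha)$ in the cube model, with absolute constants. We fix the odd prime $p$ so large that (D2) holds in both models for all large $r$.

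\emph{Step 3: separation.} The hypothesis of (D3) gives $|F(b)-F(b')|\le2R\le2/\delta$. Let $x$ be an element of smallest support in the coset of $b-b'$ modulo $\cC_p$. Represent its entries by integers of absolute value at most $p/2$. There is $w\in N$ with $|b-wb'|=|x|$, so it suffices to bound $|x|$. We have
\begin{equation}\label{eq:sep}
4R^2\ge|F(b)-F(b')|^2=\frac{\mathbb E\,|\zeta^{x(S)}-1|^2}{\alpha|\zeta-1|^2}\ge\frac{\mathbb P(x(S)\neq0)}{\alpha}.
\end{equation}
By Theorem~\ref{thm:test}, $\min\{|\operatorname{supp}x|,1/\alpha\}\le4/(c_p\delta^2)$. Fix $r$ so large that, for both primes, the right side is at most $1/(2\alpha)$. Then $|\operatorname{supp}x|\le1/(2\alpha)$.

For $i\in\operatorname{supp}x$, the events $S\cap\operatorname{supp}x=\{i\}$ are disjoint. By pairwise independence, each has probability at least $\alpha-\alpha^2|\operatorname{supp}x|\ge\alpha/2$. Using \eqref{eq:sep} again,
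\[
4R^2\ge\frac12\sum_i\frac{|\zeta^{x_i}-1|^2}{|\zeta-1|^2}\ge\frac2{\pi^2}|x|^2 .
\]
So $|x|\le5R$, which proves (D3).
\end{proof}

\begin{lemma}\label{lem:torus}
For every $\delta>0$ and $n\ge2d$, the torus model has a $\delta$-development with $\theta$ nontrivial.
\end{lemma}

\begin{proof}
Let $t$ be large, and choose distinct primes $t_1,\dots,t_d\in[t,2t]$. For $b\in\zz^d$ put $\varsigma(b)=\sum_ib_i/t_i$. Write $\rr^n=\mathbb C^d\times\rr^{n-2d}$. Let $\theta(b)$ be the dilation by $\exp(\varsigma(b)/\sqrt t)$, composed with the rotation through $2\pi b_i/t_i$ in the $i$-th copy of $\mathbb C$ for each $i$. If $\varsigma(b)=0$, then $t_i$ divides $b_i$ for all $i$. So $\ker\theta=\ker\varsigma$, and $\theta(N)$ is generated by one similarity of ratio different from $1$, with fixed point $0$.

Let $\Phi_0$ be an isometry which sends $0$ to $a_0=(t_i/2\pi)_i\in\mathbb C^d$, and whose linear part sends $e_i$ to the imaginary unit in the $i$-th copy of $\mathbb C$. Put $\Phi_b(a)=\theta(b)\Phi_0(a-b)$. Then (D1) holds. As $t\to\infty$, we have $\theta(\pm e_i)\to1$ and $|\theta(\pm e_i)a_0-\Phi_0(\pm e_i)|=O(t^{-1/2})$, while $|a_0|\to\infty$. This gives (D2) and (D4).

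For (D3), suppose that $\theta(b)\Ball(a_0,R)$ meets $\Ball(a_0,R)$, where $R\le1/\delta$. Then the ratio of $\theta(b)$ is $1+O(R/t)$, so $\varsigma(b)=O(R/\sqrt t)$. For large $t$ we also get $|\theta(b)a_0-a_0|\le3R$. Hence the vector $b'$ of least absolute residues of the $b_i$ modulo $t_i$ satisfies $|b'|\le5R$. Now $\varsigma(b-b')$ is an integer of size $O(R/\sqrt t)$. It is therefore zero, and $b-b'\in\ker\theta$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By rescaling, it is enough to construct $\eps$-hyperbolic manifolds for every small $\eps$.

\emph{The constants.} Let $\delta=\delta(\eps,100,100)$ be given by Proposition~\ref{prop:fill}. Choose $p$ and $r$ by Proposition~\ref{prop:dev}, and then $m$ by Lemma~\ref{lem:sample}. Choose $s$ by Proposition~\ref{prop:dev}, applied to the cube model on $J$. Finally, let $n'$ in \S\ref{sec:H} be any sufficiently large integer. This order of choices is possible because $\delta$ does not depend on the dimension, and $p,r$ do not depend on $\nu$.

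\emph{The fillings.} We attach a model with a development to each special point $q$.
\begin{itemize}
\item If $q=\infty$, then $(L,\Lambda)$ is the lattice model, and $g_0$ satisfies \eqref{eq:K}. We take $K=R_0=100$ and use Proposition~\ref{prop:dev}.
\item If $q$ is a clique point, then by Lemma~\ref{lem:cusps}\eqref{c2} the twisted action of $N_q$ in $q$-coordinates is the cube model, with $g_0$ as the standard inner product. Again we take $K=R_0=100$ and use Proposition~\ref{prop:dev}.
\item If $q$ is a point of tangency, then by Lemma~\ref{lem:cusps}\eqref{c3} a linear change of $q$-coordinates turns $N_q$ into a torus model. We take $K$ large enough for $g_0$, and $R_0$ so large that $\{\rho\ge R_0\}\subset O_q$. This is possible because $N_q$ has finite index in $W_q$. We then use Lemma~\ref{lem:torus} with $\delta(\eps,K,R_0)$.
\end{itemize}
In the first two cases $\{\rho\ge R_0\}\subset O_q$ as well, by \eqref{eq:rho}. In each case Proposition~\ref{prop:fill} gives a manifold $Y_q$.

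The cusp regions form finitely many $\Gamma$-orbits. Choose one region in each orbit, and identify it with some $O_q$ by an element of $H$. Since $\Gamma$ is normal in $H$, this identifies its stabilizer in $\Gamma$ with $N_q$. Remove from $X$ the $\Gamma$-translates of the corresponding sets $\{\rho\ge2R_0\}$, and call the result $X^\circ$. By Lemma~\ref{lem:cusps}\eqref{c4} and Proposition~\ref{prop:fill}, $\Gamma$ acts freely on $X^\circ$.

Glue a copy of $Y_q$ to $X^\circ/\Gamma$ along each shell $\Sigma/N_q$. By Lemma~\ref{lem:cusps}\eqref{c1} and Proposition~\ref{prop:fill}, the result is a compact $(n+1)$-manifold $\overline M$ with boundary. The metrics agree on the shells. So the interior $M$ carries a complete, asymptotically hyperbolic, $\eps$-hyperbolic metric.

\emph{The fundamental group.} The simply connected space $X$ is obtained from $X^\circ$ by attaching the contractible sets $\{\rho>R_0\}$ along connected shells. So $X^\circ$ is connected, and $\pi_1(X^\circ)$ is normally generated by the fundamental groups of the shells. These groups die in the manifolds $Y_q$. By van Kampen's theorem and Proposition~\ref{prop:fill}(3), $\pi_1(M)$ is the quotient of $\Gamma$ by the normal closure of the subgroups $\ker\theta$, one for each orbit of cusp regions.

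For the $H$-translates of $O_\infty$ and of the regions at clique points, $\theta$ is trivial, so the whole stabilizer in $\Gamma$ is killed. These stabilizers generate the kernel of the map $H\to G$ in Proposition~\ref{prop:T}. Hence $\pi_1(M)$ is a quotient of the image of $\Gamma$ in $G$. Property (T) passes to finite index subgroups and to quotients \cite{BHV08}, so $\pi_1(M)$ has property (T).

Since points of tangency exist, $M$ contains a closed geodesic by Proposition~\ref{prop:fill}(4). As $M$ is complete and negatively curved, $\pi_1(M)$ is infinite. Now modify the end of $M$ as in Lemma~\ref{lem:end}. This proves \eqref{item:open}. It also shows that $\pi_1(M)$ is torsion-free and word hyperbolic.

\emph{The closed manifold.} Put $Z=\partial\overline M$. We first arrange that $Z$ is connected and $\pi_1(Z)=\pi_1(M)$. Increase $n'$ by three, and extend all the similarities $\Phi_b$ and $\theta(w)$ to the new coordinates by scalars. The whole construction is then invariant under $O(3)$. The fixed set is a totally geodesic submanifold of codimension three, namely the manifold obtained from the old value of $n'$, and it has the same fundamental group.

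Seen from a point of its universal cover, the limit set of $\pi_1(M)$ lies in a great subsphere of codimension three in the visual sphere. By general position, the complement of the limit set is connected and simply connected. The outward normal rays from a level set of $t$ identify the quotient of this complement with $Z$. So $Z$ is connected and $\pi_1(Z)=\pi_1(M)$. Since this group is torsion-free and word hyperbolic, $\operatorname{Wh}(\pi_1Z)=0$ by \cite{BLR08}.

The manifold $Z$ bounds $\overline M$, so Theorem~\ref{thm:ont} applies to $(Z,g_\partial)$. Choose $t_1>t_0$ as in that theorem. Glue the resulting compact manifold to $\{t\le t_1\}\subset M$. This gives a closed $\eps$-hyperbolic manifold $\widehat M$. It contains $\{t\le t_1\}$ as a compact locally convex subset, so $\pi_1(M)$ is a quasiconvex subgroup of $\pi_1(\widehat M)$. This proves \eqref{item:closed}. As $n'$ may be any large integer, all large dimensions occur.
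\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By the Delorme--Guichardet theorem, the infinite subgroup $\pi_1(M)$ has bounded orbits in every isometric action of $\pi_1(\widehat M)$ on a Hilbert space. So no such action is metrically proper. The combinatorial distance on a CAT(0) cube complex is conditionally of negative type, and so are the distances on real and complex hyperbolic spaces \cite{BHV08,CCJJV}. A metrically proper action on one of these spaces would therefore give one on a Hilbert space.
\end{proof}

\section{Questions}\label{sec:questions}

The piece that closes off $M$ adds generators over which we have no control.

\begin{question}
Is there a closed manifold with curvature arbitrarily close to $-1$ whose fundamental group itself has property (T)?
\end{question}

Our proof needs high dimension both for the sampling in Lemma~\ref{lem:sample} and for the developments. Without any pinching, the existence of closed negatively curved manifolds of dimension $4$ to $7$ with Kazhdan fundamental group is raised in \cite{Ca17}. One may ask first for subgroups.

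\begin{question}
What is the least dimension of a closed strictly quarter-pinched manifold whose fundamental group has an infinite subgroup with property (T)?
\end{question}

Finally, the only finite quotient of $G$ that we use is the abelian group $\ff_2^J/\cC_2$.

\begin{question}
Are the groups $\pi_1(M)$ residually finite?
\end{question}

\begin{thebibliography}{BGH+15}

\bibitem[AK98]{AK98} E.~F. Assmus and J.~D. Key, \emph{Polynomial codes and finite geometries}, in Handbook of Coding Theory, North-Holland, 1998.

\bibitem[BGH+15]{BGHMRS} B.~Barak, P.~Gopalan, J.~H{\aa}stad, R.~Meka, P.~Raghavendra and D.~Steurer, \emph{Making the long code shorter}, SIAM J. Comput. 44 (2015).

\bibitem[BLR08]{BLR08} A.~Bartels, W.~L\"uck and H.~Reich, \emph{The $K$-theoretic Farrell--Jones conjecture for hyperbolic groups}, Invent. Math. 172 (2008).

\bibitem[BHV08]{BHV08} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

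\bibitem[Be13]{Be13} I.~Belegradek, \emph{An assortment of negatively curved ends}, J. Topol. Anal. 5 (2013); arXiv:1212.3828.

\bibitem[BW12]{BW12} N.~Bergeron and D.~T. Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. 134 (2012).

\bibitem[BKS+10]{BKSSZ} A.~Bhattacharyya, S.~Kopparty, G.~Schoenebeck, M.~Sudan and D.~Zuckerman, \emph{Optimal testing of Reed--Muller codes}, Proc. FOCS 2010.

\bibitem[Ca17]{Ca17} P.-E. Caprace, \emph{A sixteen-relator presentation of an infinite hyperbolic Kazhdan group}, arXiv:1708.09772.

\bibitem[CCJ+01]{CCJJV} P.-A. Cherix, M.~Cowling, P.~Jolissaint, P.~Julg and A.~Valette, \emph{Groups with the Haagerup property}, Birkh\"auser, 2001.

\bibitem[Co92]{Co92} K.~Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992).

\bibitem[FJ89]{FJ89} F.~T. Farrell and L.~E. Jones, \emph{Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. 2 (1989).

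\bibitem[Gi17]{Gi17} A.~Giralt, \emph{Cubulation of Gromov--Thurston manifolds}, Groups Geom. Dyn. 11 (2017).

\bibitem[GL91]{GL91} C.~R. Graham and J.~M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991).

\bibitem[Gr93]{Gr93} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[GT87]{GT87} M.~Gromov and W.~Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem[HSS13]{HSS13} E.~Haramaty, A.~Shpilka and M.~Sudan, \emph{Optimal testing of multivariate polynomials over small prime fields}, SIAM J. Comput. 42 (2013).

\bibitem[He91]{He91} L.~Hern\'andez, \emph{K\"ahler manifolds and $1/4$-pinching}, Duke Math. J. 62 (1991).

\bibitem[IN05]{IN05} H.~Izeki and S.~Nayatani, \emph{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata 114 (2005).

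\bibitem[KM12]{KM12} J.~Kahn and V.~Markovi\'c, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem[KN06]{KN06} S.~Khot and A.~Naor, \emph{Nonembeddability theorems via Fourier analysis}, Math. Ann. 334 (2006).

\bibitem[LR24]{LR24} J.-F. Lafont and L.~Ruffoni, \emph{Special cubulation of strict hyperbolization}, Invent. Math. 236 (2024).

\bibitem[LR25]{LR25} J.-F. Lafont and L.~Ruffoni, \emph{Relative cubulation of relative strict hyperbolization}, with an appendix by D.~Groves and J.~Manning, arXiv:2304.14946.

\bibitem[LMW19]{LMW19} A.~Lubotzky, J.~F. Manning and H.~Wilton, \emph{Generalized triangle groups, expanders, and a question of Agol and Wise}, Comment. Math. Helv. 94 (2019).

\bibitem[MR26]{MR26} J.~Manning and L.~Ruffoni, \emph{Incubulable hyperbolic $3$-pseudomanifold groups}, arXiv:2601.02655.

\bibitem[MSY93]{MSY93} N.~Mok, Y.-T. Siu and S.-K. Yeung, \emph{Geometric superrigidity}, Invent. Math. 113 (1993).

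\bibitem[On20]{On20} P.~Ontaneda, \emph{Riemannian hyperbolization}, Publ. Math. IH\'ES 131 (2020). Section numbers refer to the long version, \emph{Pinched smooth hyperbolization}, arXiv:1110.6374.

\bibitem[Wa00]{Wa00} M.-T. Wang, \emph{Generalized harmonic maps and representations of discrete groups}, Comm. Anal. Geom. 8 (2000).

\bibitem[YZ91]{YZ91} S.-T. Yau and F.~Zheng, \emph{Negatively $\frac14$-pinched Riemannian metric on a compact K\"ahler manifold}, Invent. Math. 103 (1991).

\end{thebibliography}

\end{document}
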